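\documentclass[12pt,a4paper,twoside,reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumitem}

\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\av}{\textnormal{av}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\td}[1]{\widetilde{#1}}
\newcommand{\ddb}{i\partial\ov\partial}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Wh}{Wh}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
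\numberwithin{equation}{section}

\title[Ricci flows that do not geometrize]{Long-time behavior of 6 dimensional Ricci flow:\\ immortal flows that do not geometrize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the product of an arbitrary closed, orientable $3$-manifold with a Heisenberg manifold carries a Ricci flow that exists for all times and whose curvature is bounded by $Ct^{-1}$. This flow splits the manifold along compressible hypersurfaces into pieces that collapse to a hyperbolic link complement and to K\"ahler--Einstein orbifolds.

In particular, in every dimension $n \geq 6$ there is an immortal Ricci flow on a closed nilmanifold that does not approach the homogeneous geometry and that collapses even in the universal cover.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In this paper we construct Ricci flows whose long-time behavior is not governed by the topology of the underlying manifold, even if this manifold is aspherical and locally homogeneous.

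Call a Ricci flow $(g_t)$ \emph{immortal} if it is non-singular and defined for all $t \geq 0$. Building on the work of Hamilton \cite{Ham} and Perelman \cite{Per}, the following has been established for closed $3$-manifolds.
\begin{enumerate}[label=(\arabic*)]
\item An immortal flow exists if and only if the manifold is aspherical, and every such flow satisfies $|{\Rm}| \leq C t^{-1}$ (Bamler \cite[Corollaries 1.2, 1.3]{Bam0}).
\item An immortal flow only collapses along incompressible fibers and only splits the manifold along incompressible tori (\cite[Theorem 1.4]{Bam0}).
\item On a flat, Nil or Sol manifold, the blowdowns of every immortal flow converge on the universal cover to the corresponding homogeneous soliton (Lott \cite{Lott10, Lott26}).
\end{enumerate}
The main obstacle in the proof of (1) and (2) is a solid torus that stays collapsed along compressible fibers. The simplicial complexes of \cite{BamC} serve to show that the flow removes such regions.

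In higher dimensions there are well-known immortal flows on manifolds that are not aspherical, for example on K\"ahler--Einstein manifolds and on Seifert bundles over K\"ahler--Einstein orbifolds (cf \cite{BGM}). These examples are geometric to begin with. They leave open whether (2) and (3) persist for aspherical manifolds, and in particular whether an immortal flow on a nilmanifold has to find the nilpotent geometry, as locally homogeneous flows do (\cite{Lau, BL}). We will show that the answer is negative.

By a \emph{Heisenberg manifold} we mean a non-trivial principal circle bundle over $T^2$.

\begin{Theorem} \label{Thm:main}
Let $N$ be any closed, connected, orientable $3$-manifold, $H$ a Heisenberg manifold and $m \geq 1$. Then there is an immortal Ricci flow $(g_t)$ on $M = N \times H$, a constant $C < \infty$ and points $o_{0,t}, \ldots, o_{2m,t} \in M$ such that the following holds for large $t$:
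\begin{enumerate}[label=(\alph*)]
\item $|{\Rm_t}| \leq C t^{-1}$.
\item The points $o_{i,t}$ are separated from one another by $2m$ disjoint, compressible hypersurfaces $\approx H \times T^2$.
\item As $t \to \infty$, the spaces $(M, t^{-1} g_t, o_{i,t})$ converge in the pointed Gromov--Hausdorff sense. For $i = 0$ the limit is a hyperbolic link complement in $N$. For $i \geq 1$ it is a complete, non-compact K\"ahler--Einstein orbifold of real dimension $4$ and finite volume, which is not locally homogeneous.
\item $\vol_t M \geq C^{-1} t^2$. In the universal cover of $(M,g_t)$, the ball of radius $\sqrt{t}$ around a lift of $o_{1,t}$ has volume at most $C t^{5/2} = o(t^3)$.
\end{enumerate}
\end{Theorem}

Note that $N$ may be spherical or reducible, in which case every Ricci flow on $N$ itself becomes singular. Choosing $N = T^3$ and taking the product with a flat torus, we obtain

\begin{Corollary}
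For every $n \geq 6$ the nilmanifold $M = H \times T^{n-3}$ carries an immortal Ricci flow with $|{\Rm_t}| \leq C t^{-1}$ and $t^{-1/2} \diam_t M \to \infty$. This flow has a blowdown limit that is not locally homogeneous, and its universal cover collapses at the scale $\sqrt{t}$.
\end{Corollary}

For comparison, the diameter and the volume of a locally homogeneous flow on this manifold grow like $t^{1/6}$.

We now describe the construction. Choose a link in $N$ with hyperbolic complement $Y$. The product $Y \times H$ carries an obvious immortal flow, and the problem lies in the remaining parts $D^2 \times S^1 \times H$. We replace each of them by the manifold
\[ W = \big\{ (z,w,\lambda,\eta) \in \IC^2 \times S^1 \times H \;\; : \;\; z^2 - w^3 = \lambda F(\eta) \big\}, \]
where $F : H \to \IC$ is a theta function. So over a generic point of $H$ the solid torus is replaced by a trefoil complement, which has the same homology but a negatively curved base orbifold. Over the zeros of $F$ the knot unties, and this kills the additional fundamental group. In section \ref{sec:prelim} we show that, for a suitable link, the replacement does not change the diffeomorphism type of $N \times H$, and that $W$ fibers over a K\"ahler--Einstein orbifold.

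In section \ref{sec:flow} we glue the flows on $Y \times H$ and $W$ (see Proposition \ref{Prop:gluing}). Their cusps do not match, so the metric on the necks is not close to either model. The main point is to show that this region retreats from the pieces instead of invading them. This follows from a barrier argument for a Busemann function on the space of left-invariant metrics (Proposition \ref{Prop:front}).

Several ideas come from earlier work. The manifold $W$ is a variant of the knot products of Kauffman and Neumann \cite{KN}, and the replacement is modeled on the knot surgery of Fintushel and Stern \cite{FS}. Branching of coprime orders is a standard device in Sasakian geometry. The gradient estimate on the necks is due to Lott and Sesum \cite{LS} in the abelian case; see \cite{GS} for nilpotent symmetry. The reduction to invariant metrics on a cusp appears in \cite{BamCusp}, and the scheme of alternately flowing and averaging in \cite{Lott26}. We deal with finitely many modes that may fail to decay by a topological argument, in the spirit of \cite{Sto}.

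We do not show that our flows are stable. We also do not know whether there are similar flows on tori or on aspherical manifolds of dimension $4$ or $5$, nor whether the bound $|{\Rm}| \leq C t^{-1}$ can fail on an aspherical manifold.

\section{Preliminaries on the topology and geometry of the pieces} \label{sec:prelim}
Let $E$ be an elliptic curve. Choose $k \geq 1$ distinct points on $E$ that are permuted by $-1$. Let $L \to E$ be the associated line bundle and $\theta$ the holomorphic section with simple zeros at these points. Equip $L$ with a hermitian metric whose curvature form $\omega_E$ is translation invariant. So if $\tau = \log |u|^2$ for $u \in L$, then $\ddb \tau = -\omega_E$ away from the zero section. Write $\omega_E = e^1 \wedge e^2$, where $e^1 + i e^2$ is a holomorphic $1$-form.

Let $H \subset L^{-1}$ be the unit circle bundle. Every Heisenberg manifold arises in this way. Denote by $e^3$ the negative of the connection form on $H$, so $de^3 = - e^1 \wedge e^2$. Define $F : H \to \IC$ by $F(\eta) = \eta(\theta)$. Then $0$ is a regular value of $F$. The map $-1$ lifts to an involution $\iota$ of $L$ that fixes $\theta$. The induced involution of $H$ preserves $F$ and $e^3$ and changes the sign of $e^1, e^2$.

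Define $W$ as in the introduction and let $(\xi_1, \xi_2) \in T^2$ act on $W$ by
\[ (z,w,\lambda,\eta) \longmapsto (\xi_1^3 z, \; \xi_1^2 w, \; \xi_1^6 \xi_2^{-1} \lambda, \; \xi_2 \eta). \]

\begin{Lemma} \label{Lem:W}
$W$ is a smooth $6$-manifold and the following holds:
\begin{enumerate}[label=(\alph*)]
\item The $T^2$-action is locally free. The map $u = z^2 \lambda^{-1} \eta^{-1}$ identifies $W/T^2$ with the complex orbifold $B$ whose underlying space is $L$ and which is branched to order $2$ along $\{ u = 0 \}$ and to order $3$ along $\{ u = \theta \}$.
\item Fix $r_0$ with $r_0^6 > \max |F|$. Then $W' = \{ |z| \leq r_0^3 \} \subset W$ is compact and
\[ (\zeta, \lambda, \eta) \longmapsto \big( \zeta^3, \; \zeta^2 (1 - \lambda F(\eta) \zeta^{-6})^{1/3}, \; \lambda, \; \eta \big) \]
is a diffeomorphism from $\{ |\zeta| \geq r_0 \} \times S^1 \times H$ onto $\{ |z| \geq r_0^3 \}$.
\item The projection $\pi : W \to S^1 \times H$ induces an isomorphism on fundamental groups and on homology with coefficients in $\IZ[\pi_1(H)]$.
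\end{enumerate}
\end{Lemma}

\begin{proof}
The defining function of $W$ is a submersion where $(z,w) \neq 0$. At the remaining points of $W$ we have $F = 0$, so $dF$ is surjective.

For (a) observe that $u$ is invariant, that $u - \theta = w^3 \lambda^{-1} \eta^{-1}$ and that all stabilizers lie in $\IZ_6 \times \{ 1 \}$. Let $\eta_0$ be a local, non-vanishing holomorphic section of $L^{-1}$. Then $\{ \lambda = 1, \eta = \eta_0 / |\eta_0| \}$ is a slice for the action. After multiplying $z, w$ by $|\eta_0|^{1/2}, |\eta_0|^{1/3}$, it becomes the smooth complex surface $\{ z^2 - w^3 = \eta_0(\theta) \}$. This is the $\IZ_2 \times \IZ_3$-cover of $L$ with the stated branching.

For (b) set $w' = w (1 - \lambda F z^{-2})^{-1/3}$. Then $(w')^3 = z^2$ and $\zeta = z / w'$ defines the inverse map.

For (c) choose $\epsilon > 0$ such that $H_1 = \{ |F| \leq \epsilon \} \approx D^2 \times F^{-1}(0)$, with $F$ being the first projection. Let $H_0$ be the closure of $H \setminus H_1$ and let $W_i$ be the part of $W$ over $H_i$. Then
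\[ W_1 \approx \{ |z^2 - w^3| \leq \epsilon \} \times S^1 \times F^{-1}(0). \]
The first factor is contractible by weighted scaling, so $W_1 \to S^1 \times H_1$ is a homotopy equivalence. The map $W_0 \to S^1 \times H_0$ is a bundle with connected fiber $\{ z^2 - w^3 = 1 \}$, and the fibers over the boundary are nullhomotopic in $W_1$. So the first claim follows from van Kampen's Theorem. Next, view $W_0$ as a bundle over $H_0$. Its fiber $\{ |z^2 - w^3| = 1 \}$ is the trefoil complement, which $\lambda$ maps to $S^1$ by a homology equivalence. By the Serre spectral sequence, the second claim holds over $H_0$ and over $\partial H_0$. We conclude using the Mayer--Vietoris sequence.
\end{proof}

Set $\Sigma = H \times T^2$ and denote the angular forms on $T^2$ by $e^4, e^5$. We identify the cross-sections of the end of $W$ with $\Sigma$ such that $e^4 = d \arg \zeta$ and $e^5 = d \arg \lambda$.

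\begin{Proposition} \label{Prop:diffeo}
Let $N$ and $m$ be as in Theorem \ref{Thm:main}. There is a link $\Gamma \subset N$ with $2m$ components and hyperbolic complement, and a framed tubular neighborhood of $\Gamma$, such that the following holds: If we replace each of the corresponding subsets $D^2 \times S^1 \times H \subset N \times H$ by $W'$, then the resulting manifold $M$ is diffeomorphic to $N \times H$. Moreover, $\pi_1(W') \to \pi_1(M)$ has the same kernel as $\pi_1(W') \to \pi_1(H)$.
\end{Proposition}

\begin{proof}
By a theorem of Myers \cite{Mye}, every link in a closed, oriented $3$-manifold is smoothly concordant to a link with hyperbolic complement. Apply this to the boundary of $m$ disjoint, flat annuli in a ball of $N$ and call the result $\Gamma$. The annuli and the concordance combine to a union $A \subset N \times [-1,1]$ of $m$ disjoint, properly embedded, nullhomotopic annuli with $\partial A = \Gamma \times \{ 1 \}$. Each has a tubular neighborhood $I \times D^2 \times S^1$, which induces the framing of $\Gamma$.

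Let $U$ arise from $N \times [-1,1] \times H$ by replacing each $I \times D^2 \times S^1 \times H$ by $I \times W'$. Then $U$ is a $7$ dimensional cobordism between $N \times H$ and $M$. Choose a map $W' \to D^2 \times S^1 \times H$ that is the identity on the boundary and whose last two components are $\pi$. It induces a map $\Psi : U \to N \times [-1,1] \times H$.

By Lemma \ref{Lem:W}(c) and van Kampen's Theorem, $\Psi$ and $\Psi|_M$ induce isomorphisms on fundamental groups. Since $A$ is nullhomotopic, this implies the last assertion. For the same reason, and by excision, the cellular chain complexes of the mapping cones of $\Psi$ and $\Psi|_M$ over $\IZ[\pi_1(N \times H)]$ are simply equivalent to complexes that are induced from based complexes over $\IZ[\pi_1(H)]$. The latter are acyclic by Lemma \ref{Lem:W}(c). So both maps are homotopy equivalences whose torsion lies in the image of $\Wh(\pi_1(H))$. The Whitehead group of a poly-$\IZ$ group vanishes (\cite{FH}). Hence $U$ is an s-cobordism, and $M \approx N \times H$ by the s-Cobordism Theorem.
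\end{proof}

On the end of $W$ we have $u = \zeta^6 \lambda^{-1} \eta^{-1}$. So the connection form of $L$ pulls back to
\[ \alpha = e^3 + 6 e^4 - e^5 . \]

\begin{Proposition} \label{Prop:KE}
There is a complete, $\iota$-invariant K\"ahler metric $g_B$ on the orbifold $B$ with $\Ric = -\frac12 g_B$ whose difference to the complex hyperbolic cusp metric
\begin{equation} \label{eq:chcusp}
 \frac{3}{\tau^2} d\tau^2 + \frac{6}{\tau} \big( (e^1)^2 + (e^2)^2 \big) + \frac{12}{\tau^2} \alpha^2
\end{equation}
goes to $0$, together with all covariant derivatives, as $\tau \to \infty$. This metric is not locally homogeneous.
\end{Proposition}

\begin{proof}
We use the following theorem of Cheng and Yau \cite{CY}; see \cite{Kob} for orbifolds. Let $\omega$ be a complete K\"ahler form with bounded geometry of all orders on local covers, and let $f$ be bounded with all derivatives. Then there is a unique function $\varphi$, bounded with all derivatives, such that $\omega + \ddb \varphi$ is uniformly equivalent to $\omega$ and $(\omega + \ddb \varphi)^2 = e^{\varphi + f} \omega^2$.

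Choose $\psi : \IR \to \IR$ with $\psi'' > 0$ such that $\psi' = e^\tau$ near $-\infty$ and $\psi = \frac{\tau}6 - 3 \log \tau + \log 18$ near $+\infty$. Set
\[ \Omega = e^{\psi(\tau)} \, |u| \, |u - \theta|^{-4/3} \; \omega_E \wedge d\tau \wedge \alpha . \]
In the charts of Lemma \ref{Lem:W}(a), this is a smooth, positive multiple of the squared modulus of the residue form $w^{-2} (e^1 + i e^2) \wedge dz$. So $\Omega$ is an orbifold volume form. Moreover,
\[ \ddb \log \Omega = \big( \tfrac16 - \psi' \big) \omega_E + \psi'' \, d\tau \wedge \alpha \]
is a K\"ahler form on the manifold $L$. In the orbifold charts it only degenerates along the branch curves, in the directions $\partial_z$ and $\partial_w$. In these directions $\ddb (|u| + |u-\theta|^{2/3})$ is positive. So let $\chi(\tau)$ be a cutoff function that equals $1$ near both curves and vanishes for large $\tau$, and multiply $\Omega$ by $\exp (\epsilon \chi (|u| + |u-\theta|^{2/3}))$. For small $\epsilon > 0$ the form $\omega = \ddb \log \Omega$ is then a K\"ahler form on $B$.

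For large $\tau$ the form $2\omega = - 6 \, \ddb \log \tau$ is the K\"ahler form of (\ref{eq:chcusp}), and $f = \log (\Omega / \omega^2) = -\frac43 \log |1 - \theta/u|$ decays with all derivatives. Let $\varphi$ be the corresponding solution and let $g_B$ be the metric with K\"ahler form $2(\omega + \ddb \varphi)$. Then $\Ric = -\frac12 g_B$, and $g_B$ is $\iota$-invariant by uniqueness. Along any sequence of points with $\tau \to \infty$, the lifts of $\varphi$ subconverge to a solution on the complex hyperbolic plane with $f = 0$. This limit vanishes by uniqueness, which proves the asymptotics. (Much finer asymptotics are known, see \cite{FHJ}.)

If $g_B$ was locally homogeneous, then it would be complex hyperbolic. So $\pi_1^{\textnormal{orb}}(B)$ would be a lattice in $PU(2,1)$. But this group is a quotient of the nilpotent group $\pi_1(W)$.
\end{proof}

\section{Construction and analysis of the Ricci flow} \label{sec:flow}
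\subsection{Setup and statement of the result}
Set $s = \log t$. Up to diffeomorphisms, the rescalings $t^{-1} g_t$ of Ricci flows are the solutions of
\begin{equation} \label{eq:NRF}
 \partial_s g = - 2 \Ric - g + \mathcal{L}_X g,
\end{equation}
where $X$ is an arbitrary time-dependent vector field.

\begin{Definition}[pieces]
A \emph{piece of type I} is a product $Y \times H$, where $(Y, g_Y)$ is a complete, non-compact, orientable $3$-manifold of finite volume and sectional curvature $-\frac14$. Its \emph{base} is $Y$ and its \emph{model metric} is
\[ \ov{g}_s = g_Y + e^{-2s/3} \big( (e^1)^2 + (e^2)^2 \big) + \tfrac13 e^{-4s/3} (e^3)^2 . \]
A \emph{piece of type II} is a copy of $W$. Its base is $B$ and its model metric is
\[ \ov{g}_s = g_B + e^{-s} |\vartheta|^2 , \]
where $\vartheta$ is an $\iota$-invariant connection form for the $T^2$-action that equals $(e^4, e^5)$ on the end. Here we identify the Lie algebra of $T^2$ with $\IR^2$ via $(e^4, e^5)$.
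\end{Definition}

The first model solves (\ref{eq:NRF}) with $X = 0$. By O'Neill's formulas, the second one does so up to an error $O(e^{-s/2})$ in every $C^j$. In both cases the curvature and its derivatives are uniformly bounded for $s \geq 0$.

Let $P$ be a finite disjoint union of pieces. Fix a smooth, proper, $\iota$-invariant function $x \geq 0$ on its base such that $\{ x \geq 1 \} \subset P$ is the union of the ends $[1,\infty) \times \Sigma$, and write $P^R = \{ x \leq R \}$. Let $\kappa = 1/\sqrt{12}$. We can choose $x$ such that on each end $\ov{g}_s$ is equal (type I) or, as $x \to \infty$, asymptotic (type II) to a \emph{cusp solution} $dx^2 + \ov{G}(x,s)$, where
\begin{align*}
 \ov{G} &= e^{-2s/3} \big( (e^1)^2 + (e^2)^2 \big) + \tfrac13 e^{-4s/3} (e^3)^2 + e^{-x} G_0 && \text{(type I)}, \\
 \ov{G} &= c e^{-2\kappa x} \big( (e^1)^2 + (e^2)^2 \big) + \tfrac{c^2}3 e^{-4 \kappa x} \alpha^2 + e^{-s} \big( (e^4)^2 + (e^5)^2 \big) && \text{(type II)}.
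\end{align*}
Here $G_0$ is a translation invariant metric on $T^2$ and $c > 0$. The cusp solutions solve (\ref{eq:NRF}) with $X = 0$ for all $x, s \in \IR$. They satisfy $\triangle x = -p$, where
\[ p = 1 \quad \text{(type I)}, \qquad p = 4 \kappa > 1 \quad \text{(type II)}. \]
We view $p$ as a locally constant function on $P$.

Assume now that the ends of $P$ are grouped into pairs. Let $M$ be the closed manifold that arises from $P^2$ by joining each pair of boundary components by a cylinder $I \times \Sigma$, using the identity of $\Sigma$. The components of $M \setminus P^1$ are called \emph{necks}. The goal of this section is the following result.

\begin{Proposition} \label{Prop:gluing}
There is a Ricci flow $(g_t)_{t \geq t_0}$ on $M$ with $|{\Rm_t}| \leq C t^{-1}$ and the following property: For every $R$ and for large $t$ there are embeddings $\phi_t : P^R \to M$, isotopic on $P^1$ to the inclusion, such that $t^{-1} \phi_t^* g_t - \ov{g}_{\log t} \to 0$ in every $C^j$-norm with respect to $\ov{g}_{\log t}$.
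\end{Proposition}

\begin{proof}[Proof that Proposition \ref{Prop:gluing} implies Theorem \ref{Thm:main}]
Let $P$ consist of $(N \setminus \Gamma) \times H$ and $2m$ copies of $W$. After an isotopy, the framing of $\Gamma$ is affine on the horospherical tori. So $M \approx N \times H$ by Proposition \ref{Prop:diffeo}, and the cross-sections of the necks are compressible. Let $o_{i,t}$ be the images under $\phi_t$ of fixed points in the pieces. Assertions (a)--(c) and the lower volume bound follow from the form of the model metrics and Proposition \ref{Prop:KE}.

By Proposition \ref{Prop:diffeo}, each component of the preimage of a copy of $W$ in $\td{M}$ is the pullback of the universal cover of $H$. The torus action lifts to an action of $S^1 \times \IR$ on this component, whose $S^1$-orbits have bounded length with respect to $t g_B + |\vartheta|^2$. A ball of radius $\sqrt{t}$ projects to a region of volume $O(t^2)$ in the quotient and has extent $O(\sqrt{t})$ in the $\IR$-direction. This proves (d). Finally, shifting time by $t_0$ does not affect the assertions.
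\end{proof}

The involution $\iota$ acts on $P$ and $M$. From now on all tensor fields are assumed to be $\iota$-invariant; our constructions will preserve this property. Schauder and interpolation estimates are always carried out on local covers, so they do not depend on the injectivity radius.

\subsection{Invariant flows on the necks}
Let $e_1, \ldots, e_5$ be the frame on $\Sigma$ that is dual to $e^1, \ldots, e^5$. Its only non-trivial bracket is $[e_1, e_2] = e_3$. The fields $e_3, e_4, e_5$ generate an action of $T^3$.

\begin{Definition}[invariance, average]
A tensor field on $I \times \Sigma$, where $I$ is an interval with coordinate $r$, is called \emph{invariant} if its coefficients with respect to $dr, e^1, \ldots, e^5$ only depend on $r$. The \emph{average} $T^\av$ of a tensor field $T$ arises by averaging these coefficients over $\Sigma$.
\end{Definition}

Both notions are preserved by diffeomorphisms of the form
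\begin{equation} \label{eq:reparam}
 (r, n) \longmapsto (f(r), \xi(r) n), \qquad \xi(r) \in T^3 .
\end{equation}
Let $\PP$ be the space of inner products on $\langle e_1, \ldots, e_5 \rangle$ for which $\langle e_1, e_2 \rangle \perp \langle e_3, e_4, e_5 \rangle$. Due to the $\iota$-symmetry, an invariant metric can be brought into the form $dr^2 + G(r)$, $G(r) \in \PP$, by a map (\ref{eq:reparam}). A prime will denote the covariant derivative with respect to arclength.

We identify a tangent vector $\dot{G}$ of $\PP$ with the endomorphism $\frac12 G^{-1} \dot{G}$ and use the trace form as inner product. Then $\PP$ is a Hadamard manifold. Every function $\log |v_1 \wedge \ldots \wedge v_j|$ is convex on $\PP$, and its gradient is the orthogonal projection onto $\langle v_1, \ldots, v_j \rangle$. The functions $\log |e_1 \wedge e_2|$ and $\log \det G$ are affine. Set
\[ q = \frac{|e_3|^2}{|e_1 \wedge e_2|^2}, \qquad Z = - \tfrac14 \nabla (q + \log \det G) = \tfrac{q}2 \big( \pr_{\langle e_1, e_2 \rangle} - \pr_{\langle e_3 \rangle} \big) - \tfrac12 \id . \]
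Then $\log q$ and $q$ are convex. So $\nabla Z \leq 0$ and the flow of $Z$ does not increase distances. The cusp solutions satisfy $q = \frac13$, $|\ov{G}'|^2 = \frac12$ and $\ov{G}'' = 0$.

Averaging commutes with the covariant derivative of an invariant metric. If this metric satisfies $|G'|, q \leq C$ and $|e_i| \leq \ell$ for all $i$, then its cross-sections have diameter $O(\ell)$ and its connection coefficients along them are bounded. So on each cross-section
\begin{equation} \label{eq:average}
 |T - T^\av| \leq C' \ell \sup ( |T| + |\nabla T| ).
\end{equation}

\begin{Lemma} \label{Lem:evolution}
Consider a solution of (\ref{eq:NRF}) for which $g$ and $X$ are invariant, and set $\Box = \partial_s - X - \triangle$. Then for every function $\varphi$ on $\PP$ and every invariant function $v$
\begin{align}
 \Box \varphi (G) &= \langle \nabla \varphi, Z \rangle - \nabla^2 \varphi (G', G'), \label{eq:boxphi} \\
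 \Box v' &= (\Box v)' + (\tfrac12 - |G'|^2) v'. \label{eq:commute}
\end{align}
Moreover,
\begin{equation} \label{eq:three}
\begin{gathered}
 \Box |G'|^2 \leq - 2 |G''|^2 + |G'|^2 (1 - 2|G'|^2), \\
 \Box q \leq q (1 - 3q), \qquad \Box \log |e_i| \leq \tfrac12 (q - 1).
\end{gathered}
\end{equation}
\end{Lemma}

\begin{proof}
The flow of $X$ has the form (\ref{eq:reparam}), so we may assume $X = 0$. The cross-sections have shape operator $G'$ and Ricci operator $\frac14 \nabla q$. So the tangential part of $\Ric$ is $\frac14 \nabla q - G'' - (\tr G') G'$ and the normal part is $- \tr G'' - |G'|^2$. Hence
\[ \partial_s G = G'' + (\tr G') G' + Z, \]
and the logarithm of the arclength element evolves by $\tr G'' + |G'|^2 - \frac12$. Since $\triangle v = v'' + (\tr G') v'$, we obtain (\ref{eq:boxphi}), (\ref{eq:commute}) and
\begin{equation} \label{eq:boxG}
 \Box G' = \nabla_{G'} Z + (\tfrac12 - |G'|^2) G' .
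\end{equation}
This gives the first inequality. The others follow from (\ref{eq:boxphi}) and convexity.
\end{proof}

\begin{Lemma} \label{Lem:invariantflow}
Let $dr^2 + G(r)$ be a metric of bounded curvature on $\IR \times \Sigma$ with $|G'|, q \leq 1$. Then it evolves into a complete, invariant solution of (\ref{eq:NRF}) with $X = 0$ for all $s \geq 0$. For $s \geq 1$ the curvature, $G'$ and all their covariant derivatives are bounded by universal constants.
\end{Lemma}

\begin{proof}
By \cite{Shi, CZ} there is a unique solution of bounded curvature, which exists until the curvature blows up. By uniqueness on the universal cover, it is invariant. The Riccati and Gauss equations bound $G', G'', q$ in terms of the curvature. So the maximum principle applies to (\ref{eq:three}) and preserves the bounds $|G'|, q \leq 1$. It follows that $|{\Rm}| \leq C (1 + |G''|)$.

Differentiating (\ref{eq:boxG}) yields $|\Box G''| \leq C (1 + |G''|)$, because the only additional term is the curvature term $R^\PP (G'' + Z, G') G'$. So for a large, universal $C_1$ we have $\Box (s |G''|^2 + C_1 |G'|^2) \leq C$ for $s \leq 1$. The same holds on any later time-interval of length $1$. This bounds $G''$, and Shi's estimates bound the higher derivatives.
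\end{proof}

\subsection{The cusps expand into the necks}
In this subsection we fix one of the cusp solutions $\ov{G}$ and a number $\beta$ with $0.4 < \beta \leq p/2$. We show that if an invariant flow is asymptotic to $\ov{G}$ at the large end of the cusp, then the region where it is close to $\ov{G}$ grows at a definite speed.

\begin{Proposition} \label{Prop:front}
There is a constant $C_0 < \infty$ such that the following holds:

Consider a complete, invariant solution of (\ref{eq:NRF}) on $\IR \times \Sigma$ for $s \in [0,S]$, and let $x$ be a smooth, time-dependent arclength coordinate. Assume that
\begin{enumerate}[label=(\roman*)]
\item $|G'|^2 \leq \frac12$ everywhere,
\item $\dist (G, \ov{G}(x,s)) = O(e^{\beta x})$ and $\Box x \to p$ as $x \to -\infty$, uniformly in $s$,
\item $\dist (G, \ov{G}(x,0)) \leq e^{\beta x}$ for $s = 0$ and $x \leq -1$.
\end{enumerate}
Then
\[ \dist (G, \ov{G}(x,s)) \leq C_0 e^{\beta (x - s/50)} \qquad \text{whenever} \qquad x \leq s/50 - C_0 . \]
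\end{Proposition}

\begin{proof}
Define a convex function on $\PP$ by
\[ b = \tfrac12 \log |e_4 \wedge e_5| \quad \text{(type I)}, \qquad b = \kappa \log |e_1 \wedge e_2| + 2 \kappa \log |e_3| \quad \text{(type II)} \]
and add a constant such that $b(\ov{G}(x,s)) = -x/2$. In both cases
\[ |\nabla b|^2 = \tfrac12, \qquad \tr \nabla b = p, \qquad \langle \nabla b, \nabla q \rangle \geq 0, \qquad \ov{G}' = - \nabla b . \]
So $\Box b(G) \leq -p/2$ by (\ref{eq:boxphi}). Set
\[ y = x + 2 b(G), \qquad J = p - \Box x. \]
Then $|y| \leq \sqrt2 \dist (G, \ov{G})$ and $y' = 1 + 2 \langle \nabla b, G' \rangle \in [0,2]$. In particular $y \geq 0$ and $|G'|^2 \geq \frac12 (y'-1)^2$. Applying (\ref{eq:commute}) to $v = x$ gives $J' = \frac12 - |G'|^2$. So
\begin{equation} \label{eq:J}
 0 \leq J \leq y - \tfrac12 \int_{-\infty}^x (y')^2 .
\end{equation}
In the coordinates $(x,s)$ we have $\Box v = \partial_s v - v'' + (p - J) v'$. Since $\Box y \leq -J$ and $p \geq 1$, it follows that
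\begin{equation} \label{eq:y}
 \partial_s y \leq y'' - y' + J (y' - 1).
\end{equation}

We first construct a barrier for $y$. Let $\ov{y} : \IR \to (0,\infty)$ be a convex $C^1$-function with $\ov{y}(-\infty) = 0$ and $\ov{y}'' = f(\ov{y}')$, where
\[ f(z) = \begin{cases} 0.4 z & \text{if } 0 < z \leq 10^{-3}, \\ 0.96 z & \text{if } 10^{-3} < z \leq 1, \\ 0.5 & \text{if } z > 1 . \end{cases} \]
So $\ov{y}$ is a multiple of $e^{0.4x}$ near $-\infty$ and grows quadratically near $+\infty$. At every point at which $\ov{y}' \leq 2$ we have
\begin{equation} \label{eq:Jbar}
 \ov{y} - \tfrac12 \int_{-\infty}^x (\ov{y}')^2 \leq \int_0^2 \frac{z - z^2/2}{f(z)} dz \leq \frac{10^{-3}}{0.4} + \frac{3/4}{0.96} + \frac{1/3}{0.5} < 1.451 .
\end{equation}
Note also that
\begin{equation} \label{eq:numerical}
 f(z) + 1.451 \max \{ z - 1, 0 \} < 0.98 z \qquad \text{for} \quad 0 < z \leq 2.
\end{equation}
By (iii) and since $y' \leq 2$, we can translate $\ov{y}$ by a universal amount such that $y < \ov{y}$ at time $0$. We claim that $y < \td{y} := \ov{y} (x - s/50)$ at all times.

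Assume not. By (ii), since $\beta > 0.4$ and since $y' \leq 2$, the inequality holds for large $|x|$. So there is a first time and a point at which $y = \td{y}$. At this point $z := y' = \td{y}' \in (0,2]$, $y'' \leq f(z)$ and $\partial_s y \geq - z/50$. Moreover,
\[ \int_{-\infty}^x \big( (y')^2 - (\td{y}')^2 \big) \geq 2 \int_{-\infty}^x \td{y}' (y - \td{y})' = 2 \int_{-\infty}^x \td{y}'' (\td{y} - y) \geq 0 . \]
So $0 \leq J < 1.451$ by (\ref{eq:J}) and (\ref{eq:Jbar}). Now (\ref{eq:y}) and (\ref{eq:numerical}) yield $\partial_s y < - z/50$, which is a contradiction.

Hence there is a universal $x_1 \geq 1$ such that on $\mathcal{U} = \{ x \leq s/50 - x_1 \}$
\begin{equation} \label{eq:ysmall}
 J \leq y \leq \tfrac1{10} e^{0.4 (x + x_1 - s/50)} .
\end{equation}

Next, let $\rho$ be the distance from $G$ to the geodesic $\ov{G}(\IR, s) \subset \PP$. The flow of $-\nabla b$ preserves this geodesic and does not increase distances. So where $\rho > 0$ we have
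\[ \rho' \leq |G' + \nabla b| \leq \sqrt{y'} . \]
Integrating over unit intervals and using (\ref{eq:ysmall}), we find that $\rho \leq \sum_{j \geq 0} \sqrt{y(x-j,s)}$ is universally bounded on $\mathcal{U}$. The flow of $Z$ for time $\sigma$ maps $\ov{G}(x,s)$ to $\ov{G}(x + p\sigma, s + \sigma)$ and does not increase distances either. Since the distance to a geodesic is convex, (\ref{eq:boxphi}) implies $\Box \rho \leq 0$ where $\rho > 0$.

So $y$ and $\rho$ are bounded subsolutions on $\mathcal{U}$ that go to $0$ as $x \to -\infty$. The function $e^{\beta (x - s/50)}$ is a supersolution on $\mathcal{U}$, because $p - J - \beta - \frac1{50} > 0$. By (iii) and the maximum principle, $y, \rho \leq C e^{\beta (x - s/50)}$ on $\mathcal{U}$.

Finally, let $\ov{G}(x', s)$ be the point of the geodesic that is closest to $G$. Comparing the values of $b$ gives $|x - x'| \leq y + \sqrt2 \rho$. So $\dist (G, \ov{G}(x,s)) \leq y + 2\rho$.
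\end{proof}

\subsection{The linearized flow on the pieces}
We recall the Ricci--DeTurck flow. Let $\widehat{g}_s$, $\widehat{X}_s$ solve (\ref{eq:NRF}) on a closed manifold up to an error $\mathcal{E}$, and assume that the curvature, $\widehat{X}$ and $\mathcal{E}$ are bounded with all derivatives. Consider (\ref{eq:NRF}) with
\begin{equation} \label{eq:DeTurck}
 X^k = \widehat{X}^k + g^{ij} (\Gamma_{ij}^k - \widehat\Gamma_{ij}^k).
\end{equation}
This is a strictly parabolic equation for $h = g - \widehat{g}$, and we will use two standard facts about it. First, if $\mathcal{E}$ and the initial value of $h$ are small in a sufficiently high $C^j$-norm, then on a given finite time-interval the solution exists and is small in a given $C^{j}$-norm. Second, as long as $h$ is small in $C^2$, all its derivatives at time $s$ are controlled by the bounds on the background during $[s-1,s]$.

Where $\widehat{g} = \ov{g}$ and $\widehat{X} = 0$, the equation reads
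\begin{equation} \label{eq:h}
\begin{gathered}
 D_s h = \triangle h + 2 \Rm (h) + Q, \\
 |Q| \leq C \big( |h| |\nabla^2 h| + |\nabla h|^2 + |h|^2 + e^{-s/2} \big).
\end{gathered}
\end{equation}
Here $D_s$ is the time derivative of the coefficients in a $\ov{g}_s$-orthonormal frame whose vertical vectors change only by scaling. Our sign convention is $\Rm(\ov{g}) = \Ric$.

Using such a frame, we average $h$ over the fibers $H$ or over the $T^2$-action. The result is a section $h^\flat$ of the bundle $S^2 (T^*Y \oplus \IR^3)$ or $S^2 (T^* B \oplus \IR^2)$ over the base of $P$. Averaging commutes with $D_s$ and with $\triangle + 2 \Rm$. On averaged tensors the latter operator becomes
\[ \cA = \triangle_Y + 2 \Rm_Y + \cA_H \quad \text{(type I)}, \qquad \cA = \triangle_B + 2 \Rm_B \quad \text{(type II)}, \]
in the second case up to an error $O(e^{-s/2}) (|h| + |\nabla h|)$. The curvature terms only act on the horizontal block. The term $\cA_H$ is the constant, symmetric endomorphism induced by the operator $\triangle + 2 \Rm$ of the fiber. It vanishes on the horizontal block and is a rough Laplacian on the mixed block. The fiber has sectional curvatures $-\frac34 q, \frac14 q, \frac14 q$, where $q = \frac13$, and its Laplacian acts on left-invariant, traceless symmetric tensors by $-\frac32 q$. So on the vertical block
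\[ \langle \cA_H h, h \rangle = - q \big( (h_{11} + h_{22} - h_{33})^2 + 4 h_{13}^2 + 4 h_{23}^2 \big). \]
Hence $\cA_H \leq 0$. The operator $\cA$ is independent of $s$, self-adjoint on $L^2$ and bounded from above. Let $\Pi$ be its spectral projection for $[0,\infty)$ and $V$ the image of $\Pi$.

\begin{Lemma} \label{Lem:linear}
$V$ is finite dimensional. There are constants $\mu > 0$, $0 < \delta < 0.1$ and $C_0 < \infty$ such that for
\[ \beta = p/2 - \delta, \qquad \Vert u \Vert_\beta = \sup e^{-\beta x} |u| \]
the following holds: $\Vert \nabla^j v \Vert_\beta < \infty$ for all $v \in V$, $j \geq 0$, and
\[ \Vert e^{\sigma \cA} (1 - \Pi) u \Vert_\beta \leq C_0 e^{-\mu \sigma} \Vert u \Vert_\beta \qquad \text{for all} \quad \sigma \geq 1. \]
\end{Lemma}

Note that the cross-sections of the base have volume $\asymp e^{-px}$. So $\Vert u \Vert_{L^2} \leq C \Vert u \Vert_\beta$.

\begin{proof}
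We first show that $- \int \langle \cA u, u \rangle \geq c \int |u|^2$, for some $c > 0$, if $u$ is compactly supported far out in the cusps. For the mixed and vertical blocks this follows from $\cA_H \leq 0$ and $\int |\nabla |u||^2 \geq c \int |u|^2$, which holds since $\triangle x \to -p$ and $|\nabla x| \to 1$. For the horizontal block we use Koiso's formula \cite{Koi}. It implies
\[ \int |\nabla u|^2 - 2 \langle \Rm(u), u \rangle \geq - \int \sum_{i < j} K_{ij} (u_i + u_j)^2, \]
where $u_i$ are the eigenvalues of $u$ and $K_{ij}$ the sectional curvatures in an eigenbasis. These curvatures are uniformly negative on the cusps and $\sum_{i<j} (u_i + u_j)^2 \geq |u|^2$. This proves the claim.

So the essential spectrum of $\cA$ lies in $(-\infty, -c]$. Hence $\dim V < \infty$ and the remaining spectrum lies in $(-\infty, -2\mu]$ for some $\mu > 0$.

We now use the conjugation argument of Combes and Thomas. Let $\psi$ be a bounded $2\delta$-Lipschitz function of $x$. The quadratic forms of $e^\psi \cA e^{-\psi}$ and $\cA$ differ by $O(\delta) \Vert u \Vert_{H^1}^2$. So for small $\delta$ the resolvent of $e^\psi \cA e^{-\psi}$ at $z$ is bounded by $C(1+|z|)^{-1}$ on a fixed contour around the non-negative eigenvalues, and on the boundary of a fixed sector with vertex $-\mu$ around the negative axis. Integrating over these contours gives, for $\sigma \geq \frac12$,
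\[ \Vert e^\psi \Pi u \Vert_{L^2} \leq C \Vert e^\psi u \Vert_{L^2}, \qquad \Vert e^\psi e^{\sigma \cA} (1 - \Pi) u \Vert_{L^2} \leq C e^{-\mu \sigma} \Vert e^\psi u \Vert_{L^2}. \]
By truncation, these bounds also hold for unbounded $\psi$.

By the mean value inequality, a solution of $\partial_\sigma u = \cA u$ is bounded at a point with $x = x_0$ by $C e^{p x_0 / 2}$ times its local $L^2$-norm. For $\psi = -2\delta |x - x_0|$ we have $\Vert e^\psi u \Vert_{L^2} \leq C e^{-\delta x_0} \Vert u \Vert_\beta$, which yields the decay estimate. For the assertion on $V$ take $\psi = \delta x$ and note that every $v \in V$ is the projection of a compactly supported section.
\end{proof}

\subsection{The inductive step}
A \emph{chart} is an embedding $\phi : P^R \to M$ that is the identity on $P^1$ and has the form (\ref{eq:reparam}) on the ends. Given a chart, we identify $P^R$ with its image and set $\CC_R = M \setminus P^{R/2}$. For a metric $g$ on $M$, the quantities $G$, $q$ and $|e_i|$ will refer to $g^\av$.

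We will choose constants
\begin{equation} \label{eq:constants}
 S, \quad (K_j)_{j \geq 0}, \quad \ov{a}, \quad D, \quad \varepsilon, \quad \ell, \quad R_0
\end{equation}
in this order. Each of $S, K_j, D, R_0$ has to be sufficiently large and each of $\ov{a}, \varepsilon, \ell$ sufficiently small, depending on the preceding ones.

\begin{Definition}[admissible pair] \label{Def:admissible}
A metric $g$ on $M$ and a chart $\phi : P^R \to M$ form an \emph{$(R,s)$-admissible pair} if the following holds for $h = \phi^* g - \ov{g}_s$ and all $j \geq 0$:
\begin{enumerate}[label=(\roman*)]
\item On $P^R$ we have $|h| \leq \frac1{10} e^{\beta (x - R)}$ and $|\nabla^j h| \leq K_j$ with respect to $\ov{g}_s$.
\item On $\CC_R$ we have $\frac12 g^\av \leq g \leq 2 g^\av$ and $|\nabla^j g|, |\nabla^j G'| \leq K_j$ with respect to $g^\av$.
\item On $\CC_R$ we have $|G'|^2 \leq \frac12 + \varepsilon$, $q \leq \frac13 + \varepsilon$ and $|e_i| \leq \ell$ for all $i$.
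\item On $\{ R - D \leq x \leq R \}$ the metric $\phi^* g^\av$ has the form $dx^2 + G(x)$.
\end{enumerate}
For such a pair we extend $h^\flat$ by zero and set $a(g,\phi) = \Pi (e^{\beta R} h^\flat) \in V$.
\end{Definition}

Equip $V$ with the $L^2$-norm and set $\Lambda = e^\beta e^{S \cA} |_V$. Then $\Vert \Lambda^{-1} \Vert \leq e^{-0.4} < 0.7$.

\begin{Proposition} \label{Prop:step}
The constants (\ref{eq:constants}) can be chosen such that the following holds:

Let $R \geq R_0$, $s \geq 10R$ and let $(g,\phi)$ be an $(R,s)$-admissible pair with $|a(g,\phi)| \leq \ov{a}$. Then there is a solution of (\ref{eq:NRF}) on $[s, s+S]$ from $g$ to a metric $g_+$, and a chart $\phi_+$, such that:
\begin{enumerate}[label=(\alph*)]
\item The curvature of this solution is bounded independently of $R$, $s$ and $(g,\phi)$. On $P^{R-D}$ its difference to $\ov{g}$ is $O(e^{\beta(x-R)})$ and has uniformly bounded derivatives.
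\item $(g_+, \phi_+)$ is $(R+1, s+S)$-admissible and depends continuously on $(g,\phi)$ in the smooth topology.
\item $|a(g_+, \phi_+) - \Lambda a(g,\phi)| \leq \ov{a}/10$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We denote the elapsed time by $\sigma \in [0,S]$. Constants called $C_0$ are independent of (\ref{eq:constants}), and constants called $C$ may depend on $S$ and the $K_j$. We write $o(1)$ for a quantity that can be made arbitrarily small by the choice of $D, \varepsilon, \ell, R_0$, and $o_R(1)$ if the choice of $R_0$ suffices. Set $R' = R - \frac12 D$. By (i) and interpolation, $h = o(1)$ in every $C^j$ on $P^{R - D/4}$.

\medskip
\textit{Step 1: The background.}
On each component of $M \setminus P^{R-D}$ write $g^\av = dr^2 + G(r)$. By (iv) we have $r = \pm x + \text{const}$ near its two ends. At both ends, interpolate to the cusp solution over $\{ R' - 2 \leq x \leq R'-1 \}$ and continue this cusp to $x = -\infty$. We obtain a metric on $\IR \times \Sigma$ with $|G'|, q \leq 1$. Let $g^*_\sigma$ be its evolution from Lemma \ref{Lem:invariantflow}.

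We put $g^*$ into a smoothing gauge. Let $f(r)$ be a function with universally bounded derivatives that equals $\pm p$ on the two half-lines $\{ x \leq R-1 \}$, with the same signs as before. Solve $\Box v = f(v)$ with initial value $v = r$. By (\ref{eq:commute}) and the maximum principle, $|\log v'| \leq C_0 \sigma$. So we can use $v$ as the new coordinate $r$. Then $g^*$ solves (\ref{eq:NRF}) for an invariant vector field $X^*$. The cusp solutions are already in this gauge, with $X^* = 0$.

On $[0,S]$ all derivatives of the curvature, of $G'$, of $dr$ and of $X^*$ are bounded in terms of $S$ and the $K_j$. By Lemma \ref{Lem:invariantflow} and interior estimates for $v$, they are bounded on $[2,S]$ in terms of $S$ alone. As $D \to \infty$, the initial data approach the cusp on larger and larger neighborhoods of $\{ x = R' \}$. So by compactness and uniqueness, $(g^*, X^*)$ differs from the cusp solution by $o(1)$ in every $C^j$ on $\{ R' \leq x \leq R' + 1 \} \times [0,S]$.

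Let $(\widehat{g}, \widehat{X})$ be equal to $(\ov{g}_{s+\sigma}, 0)$ on $P^{R'}$ and to $(g^*_\sigma, X^*_\sigma)$ on $M \setminus P^{R'+1}$, and interpolate in between using a fixed cutoff function. Then $\mathcal{E} = o(1)$ in every $C^j$. By (\ref{eq:average}) the same is true for $g - \widehat{g}$ at $\sigma = 0$. So the solution $g_\sigma$ of (\ref{eq:NRF}), (\ref{eq:DeTurck}) exists on $[0,S]$ and $h_\sigma = g_\sigma - \widehat{g}_\sigma = o(1)$ in every $C^j$. In particular its curvature is uniformly bounded. Set $g_+ = g_S$. By the interior estimates,
\begin{equation} \label{eq:smoothing}
 \text{all derivatives of $h_S$ are bounded in terms of $S$ alone.}
\end{equation}

\medskip
\textit{Step 2: The pieces.}
On $P^{R'}$ equation (\ref{eq:h}) implies $(\partial_\sigma - \triangle) |h|^2 \leq C |h|^2 + C e^{-s}$. Recall that $s \geq 10 R$ and that $|h| \leq 1$ on $\partial P^{R'}$. So the maximum principle gives $|h|^2 \leq C ( e^{2\beta(x-R)} + e^{8 \beta (x - R')} )$. With $R'' = R - \frac34 D$ we obtain
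\begin{equation} \label{eq:hrough}
 |h_\sigma| \leq C e^{\beta(x-R)} \qquad \text{on} \quad P^{R''+2} .
\end{equation}
This proves (a).

On unit balls we have $|\nabla h|^2 \leq C \sup |h| \cdot \sup (|h| + |\nabla^2 h|)$. So $|Q| \leq o(1) e^{\beta(x-R)}$ on $P^{R''}$. The fibers of $P$ have diameter $O(e^{-s/3})$, so the same bound holds for $|h - h^\flat|$. Let $u = e^{\beta R} h^\flat$ be the section from Definition \ref{Def:admissible} and set
\[ w_\sigma = e^{\beta R} h_\sigma^\flat - e^{\sigma \cA} u . \]
On $P^{R''}$ we have $w_0 = 0$, $|w| \leq C e^{\beta x}$ and $|(\partial_\sigma - \cA) w| \leq o(1) e^{\beta x}$. By the maximum principle $|w| \leq (o(1) + C e^{\beta(x - R'')}) e^{\beta x}$. Hence
\begin{equation} \label{eq:hlinear}
 | e^{\beta R} h_S - e^{S\cA} u | \leq o(1) e^{\beta x} \qquad \text{on} \quad P^{R-D+4}.
\end{equation}
By Lemma \ref{Lem:linear} we have $\Vert e^{S \cA} u \Vert_\beta \leq C_0 e^{-\mu S} + C \ov{a}$. So if $\ov{a}$ is small enough, then
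\begin{equation} \label{eq:hfine}
 |h_S| \leq C_0 e^{-\mu S} e^{\beta(x-R)} \qquad \text{on} \quad P^{R-D+4}.
\end{equation}

\medskip
\textit{Step 3: The necks.}
On $\CC_R \times [0,S]$ we have $|e_i| \leq C \ell$, and $\widehat{g}$ is invariant up to an error $o_R(1)$. By (\ref{eq:average}), $g_\sigma$ and $X$ differ from their averages by $O(\ell) + o_R(1)$ in every $C^j$. So $g_\sigma^\av$ satisfies (\ref{eq:NRF}), and hence (\ref{eq:three}), up to errors of this size. We may assume that these errors are much smaller than $\varepsilon$. The right-hand sides in (\ref{eq:three}) then remain negative at the thresholds in (iii). On $\partial \CC_R$ the inequalities in (iii) hold at all times, by (\ref{eq:hrough}) and interpolation, if $R_0$ is large. So by the maximum principle, (iii) holds on $\CC_R \times [0,S]$.

\medskip
\textit{Step 4: The transition region.}
Consider an end of $P$. Let $x^*$ be the arclength coordinate of $g_+^\av$ on the adjacent neck that agrees with $x$ on $\{ x = R-D \}$ and increases in the same direction. Set $\Theta = e^{-\mu S} + e^{-S/125}$. We claim that for $g_+^\av$
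\begin{equation} \label{eq:transition}
 \dist \big( G, \ov{G}(x^*, s+S) \big) \leq C_0 \Theta e^{\beta(x^* - R)} \qquad \text{if} \quad R - D \leq x^* \leq R+3 .
\end{equation}

Otherwise, fix all constants up to $D$ and take a sequence of counterexamples with $\varepsilon, \ell \to 0$ and $R \to \infty$ to which Steps 1--3 apply. Replace $x$ by $x - R$. Apply the diagonalizable automorphism of $\langle e_1, \ldots, e_5 \rangle$ that carries $\ov{G}(R + \cdot, s + \cdot)$ to $\ov{G}$. It acts on $\PP$ by an isometry that preserves $q$ and $Z$. By the derivative bounds and Step 3, the averaged flows on $\CC_R$ subconverge to a complete, invariant solution of (\ref{eq:NRF}) on $\IR \times \Sigma$ with $|G'|^2 \leq \frac12$.

By (\ref{eq:hrough}), the limit differs from the cusp solution by $O(e^{\beta x})$ as $x \to -\infty$. By interpolation, $X$ and all derivatives of this difference decay exponentially as well. Let $\td{x}$ be the arclength coordinate with $\td{x} - x \to 0$ as $x \to -\infty$. Then assumptions (i) and (ii) of Proposition \ref{Prop:front} hold for $\td{x}$, and assumption (iii) follows from Definition \ref{Def:admissible}(i). So if $S$ is large, then at time $S$
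\[ \dist (G, \ov{G}(\td{x}, S)) \leq C_0 e^{-S/125} e^{\beta \td{x}} \qquad \text{for} \quad \td{x} \leq 4. \]
By (\ref{eq:hfine}), $\td{x}$ differs from the limit of $x^* - R$ by at most $C_0 e^{-\mu S} e^{-\beta D}$. So for a suitable $C_0$ the limit satisfies (\ref{eq:transition}) with strict inequality. This is a contradiction.

\medskip
\textit{Step 5: The new chart.}
Let $\chi(x)$ be a fixed cutoff function that vanishes for $x \leq R-D$ and equals $1$ for $x \geq R - D + \frac12$. Let $\phi_+ = \phi$ on $P^{R-D}$, and extend it to $P^{R+1}$ along the flow of the invariant vector field
\[ (1 - \chi) \partial_x + \chi \nabla^{g_+^\av} x^* . \]
By (\ref{eq:hfine}), this field differs from $\partial_x$ by at most $C_0 \Theta e^{-\beta D}$ on $\{ R - D \leq x \leq R-D+2 \}$. The new coordinate differs from $x^*$ by at most the same amount. Property (iv) holds by construction. The differences between $g_+$ and $g_+^\av$, and between $\ov{g}$ and the cusp solutions, are $O(\ell) + o_R(1)$. We may assume that they are less than $\Theta e^{-\beta D}$. So (\ref{eq:hfine}) and (\ref{eq:transition}) give
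\[ | \phi_+^* g_+ - \ov{g}_{s+S} | \leq C_0 \Theta e^{\beta(x - R - 1)} \qquad \text{on} \quad P^{R+1}. \]
We choose $S \geq 10$ so large that $C_0 \Theta \leq \frac1{100}$, here and in (\ref{eq:transition}).

The map $\phi_+$ is an embedding. Otherwise the ranges in (\ref{eq:transition}) that belong to the two ends of some neck would overlap in an interval of length $1$. By (\ref{eq:transition}), $\log \det G$ would then strictly decrease across this interval in both directions.

By (\ref{eq:smoothing}) and the bounds on $g^*$ in Step 1, the derivatives in (i) and (ii) are bounded for $(g_+,\phi_+)$ in terms of $S$ alone. We choose the $K_j$ larger than these bounds. The bilipschitz bound in (ii) and property (iii) follow from Step 3. All constructions are given by fixed cutoff procedures and by solutions of well-posed differential equations. So they depend continuously on $(g,\phi)$, and (b) follows.

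Finally, consider the difference between $e^{\beta(R+1)} (\phi_+^* g_+ - \ov{g}_{s+S})^\flat$ and $e^\beta e^{S\cA} u$. By (\ref{eq:hlinear}) it is at most $o(1) e^{\beta x}$ for $x \leq R-D$, and it is at most $C e^{\beta x}$ elsewhere. So its $L^2$-norm is at most $o(1) + C e^{-\delta(R-D)} = o(1)$. Applying $\Pi$ yields (c).
\end{proof}

\subsection{Proof of Proposition \ref{Prop:gluing}}
Set $R = R_0$ and $s = 10 R_0$. We first construct a family of initial data.

Equip $P^{R-D-1}$ with $\ov{g}_s$, interpolate to the cusp solutions over $\{ R-D-1 \leq x \leq R-D \}$ and continue these up to $x = R$. For $x \geq R$ the geodesics $\ov{G}(\cdot, s)$ lie in the convex set $\{ q \leq \frac13, \; |e_i| \leq \ell \} \subset \PP$. So the two geodesics that belong to a neck can be joined within this set by a broken geodesic. Parameterize it with speed at most $1/\sqrt2$ such that it rests near its corners and has universally bounded derivatives. This defines a metric $g$ on $M$ and a chart $\phi : P^R \to M$.

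Let $\chi$ be a cutoff function that equals $1$ on $P^{R/4}$ and vanishes outside $P^{R/4+1}$. For $v$ in the ball $\mathcal{D} = \{ |v| \leq \ov{a} \} \subset V$ set
\[ g^v = g + e^{-\beta R} \chi v . \]
We may assume that the $K_j$ exceed the universal bounds above, that $\ov{a}$ is small and that $R_0$ is large. By Lemma \ref{Lem:linear}, the pair $(g^v, \phi)$ is then $(R,s)$-admissible and $a_0(v) := a(g^v,\phi)$ satisfies $|a_0(v) - v| \leq \ov{a}/10$.

We now apply Proposition \ref{Prop:step} as often as possible. Note that the condition $s \geq 10R$ is preserved. Set $\mathcal{D}_0 = \mathcal{D}$ and, inductively,
\[ \mathcal{D}_{k+1} = \{ v \in \mathcal{D}_k \;\; : \;\; |a_k(v)| \leq \ov{a} \}, \]
where $a_k : \mathcal{D}_k \to V$ is the value of $a$ after $k$ steps. The sets $\mathcal{D}_k$ are compact. The maps
\[ \epsilon_0 = a_0 - \id, \qquad \epsilon_k = a_k - \Lambda a_{k-1} \quad (k \geq 1) \]
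are continuous on $\mathcal{D}_k$ and bounded by $\ov{a}/10$. Extend them continuously to $\mathcal{D}$, with the same bound. Since $\Vert \Lambda^{-1} \Vert < 0.7$, the series $- \sum_{k \geq 0} \Lambda^{-k} \epsilon_k$ defines a continuous map $\mathcal{D} \to \mathcal{D}$. By Brouwer's Theorem it has a fixed point $v$. If $v \in \mathcal{D}_k$, then
\[ a_k(v) = \Lambda^k \Big( v + \sum_{j \leq k} \Lambda^{-j} \epsilon_j(v) \Big) = - \sum_{j > k} \Lambda^{k-j} \epsilon_j(v), \]
so $|a_k(v)| \leq \ov{a}$ and $v \in \mathcal{D}_{k+1}$. Hence $v$ lies in every $\mathcal{D}_k$.

So the solution of (\ref{eq:NRF}) starting from $g^v$ exists for all times. After pulling back by diffeomorphisms and rescaling, it becomes a Ricci flow on $[e^{s}, \infty)$. Since $R$ increases by $1$ in each step, Proposition \ref{Prop:step}(a) and interpolation yield the curvature bound and the convergence to the model metrics. This finishes the proof of Proposition \ref{Prop:gluing} and hence of Theorem \ref{Thm:main}. \qed

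\end{document}
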